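# Algebraic leaves of foliations integrable by quadratures

Claude

*Autonomous unpublished manuscript*

**Abstract:** A foliation is integrable by quadratures if it is cut out by a sequence of 1-forms, each of which is closed, up to a flat twist, along the leaves of the previous ones. The class contains all foliations with a complete set of Liouvillian first integrals. We prove the conjecture of Ekedahl, Shepherd-Barron and Taylor for these foliations, in every dimension and corank: if the foliation is $p$-closed for almost all $p$, then it is algebraically integrable. For the same class we prove the integrality criterion conjectured by Lam and Litt: a leaf whose Taylor coefficients at a regular point lie in a finitely generated ring is algebraic. We also show that: i) integrability by quadratures passes to the Zariski closure of every leaf, and ii) a convergent transcendental power series with integer coefficients satisfies no first order equation with a Liouvillian first integral, even at a singular point.

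## 0. Introduction

This article is about recognizing the algebraic solutions of a nonlinear differential equation from their arithmetic. Two conjectures address the question. The conjecture of Ekedahl, Shepherd-Barron and Taylor [ESBT99] concerns all the leaves at once: a foliation whose reductions are stable under $p$-th powers for almost all $p$ should be algebraically integrable. The conjecture of Lam and Litt [LaLi25, §1.1] concerns a single leaf, and is a converse to Eisenstein's theorem: a leaf whose Taylor coefficients at a regular point lie in a finitely generated ring should be algebraic. Lam and Litt also predict that a weaker condition, which we call weak integrality, is enough.

For linear equations the first conjecture is the Grothendieck–Katz conjecture. Its solvable case is due to the Chudnovskys, André and Bost ([ChCh85], [An04], [Bo01]), and Bost's theorem also covers flat torsors under solvable groups. We treat the nonlinear solvable case of both conjectures. A foliation is integrable by quadratures if it is defined by 1-forms $\omega_1,\dots,\omega_q$ with algebraic coefficients satisfying
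$$d\omega_i\equiv\eta_i\wedge\omega_i,\qquad d\eta_i\equiv 0\pmod{\omega_1,\dots,\omega_{i-1}}.$$
Examples are the systems with a complete set of Liouvillian first integrals and the completely integrable Hamiltonian systems. No group is assumed to act.

The closest earlier result is due to Liu [Li26, Theorem A], who proved the first conjecture for transversely affine foliations of corank 1, which is the case $q=1$. Vector fields with separated variables were studied by Grabowski [Gr26]. In higher corank the intermediate foliations $\omega_1=\dots=\omega_i=0$ need not be $p$-closed, so the corank 1 theorem cannot be iterated.

**Theorem 3.1.** *Let $\mathcal F$ be a foliation on a complex variety, $p$-closed for almost all $p$.*

*i) If $\mathcal F$ is integrable by quadratures, then it is algebraically integrable.*

*ii) In general, every Liouvillian first integral of $\mathcal F$ is functionally dependent on the rational first integrals.*

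Lam and Litt proved their conjecture for Picard–Fuchs and isomonodromy equations at initial conditions of geometric origin. They also treated some linear equations, such as those of families of elliptic curves, at all initial conditions. Our main result applies to nonlinear equations at all regular initial conditions.

**Theorem 3.4.** *Let $\mathcal F$ be a foliation on a complex variety $X$, integrable by quadratures.*

*i) Every integral leaf through a regular point of $\mathcal F$ is algebraic.*

*ii) If the $\eta_i$ can be taken to be zero, there is a proper closed subset $D\subset X$ such that every weakly integral leaf not contained in $D$ is algebraic. In corank 1 one can take $D=\emptyset$.*

The proof has a geometric part and an arithmetic part. A special leaf may lie in the locus where the forms $\omega_i,\eta_i$ have poles or become dependent. In section 2.2 we show that the foliation on its Zariski closure is still integrable by quadratures. In section 3.2 we show that a Zariski dense convergent arc with integral coefficients is never tangent to a twisted closed 1-form. Here we use the dichotomy for such forms: either the twist can be removed on a finite cover, or the form comes from a linear equation on a curve. The Cartier operator and Bost's theorem exclude the first case, and the theory of $G$-functions reduces the second case to the first.

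Both conjectures remain open for general foliations. We also do not prove that weak integrality suffices when the $\eta_i$ are nonzero.

## 1. Preliminaries

Varieties are irreducible and defined over an algebraically closed field $k$ of characteristic 0. Outside of this section and sections 2.3 and 3.1, $k=\mathbb C$. Let $K$ be the function field of a variety $X$. An *algebraic form* on $X$ is an element of $\Omega^\bullet_{\bar K/k}$, i.e. a rational form on a generically finite cover of $X$.

A foliation $\mathcal F$ is a $K$-subspace of $\mathrm{Der}_k(K)$ closed under the bracket. It extends uniquely to $\bar K$. A point is *regular* if $X$ is smooth there and $\mathcal F$ is a subbundle of $T_X$. A leaf is *algebraic* if it has the same dimension as its Zariski closure. The foliation is *algebraically integrable* if its general leaves are the fibers of a rational map.

The letter $R$ always denotes a finitely generated subring of $k$ over which the data are defined. We enlarge it freely by finitely many elements. We write $R_{(p)}=R\otimes\mathbb Z_{(p)}$.

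**Definition 1.1.** *$\mathcal F$ is $p$-closed for almost all $p$ if a dense open set of regular points has a model over some $R$ such that, for every maximal ideal $\mathfrak m$, the reduction of $\mathcal F$ is stable under $v\mapsto v^p$, where $p=\operatorname{char}R/\mathfrak m$.*

This property passes to generically finite covers, since they are generically étale.

**Definition 1.2.** *Write the leaf through a regular point as a graph $y=y(u)$, where $(u,y)$ are regular functions forming local coordinates centered at the point. The leaf is said to be:*

*a) integral if the Taylor coefficients of $y(u)$ lie in some $R$;*

*b) weakly integral if they lie in $R\otimes\mathbb Q$, and those of degree $\le n(p)$ lie in $R_{(p)}$, for a function $n$ on the primes with $n(p)/p\to\infty$.*

By Hensel's lemma the expansion along the leaf of any regular function then has the same property. Condition b) is called $\omega(p)$-integrality in [LaLi25].

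We will use the following known results.

**(A)** [Bo01, Theorem 2.3]. Let $G$ be an algebraic group over a number field. A Lie subalgebra of $\operatorname{Lie}G$ whose reductions at almost all primes are stable under $p$-th powers is *algebraic*, i.e. it is the Lie algebra of an algebraic subgroup.

**(B)** [CLP22, Theorem 2.2], which rests on [CoPe14] and [LPT16]. Let $\omega\neq0$ and $\eta$ be rational 1-forms on a complex projective manifold with $d\omega=\eta\wedge\omega$ and $d\eta=0$. Then either $\ker\omega$ is defined by a closed rational form on a generically finite cover, or it is the pullback by a rational map of a transversely affine Riccati foliation on a surface.

By a theorem of Liouville such a Riccati foliation has an invariant multisection [CoPe14, §2.4], which we can move to infinity after a base change. Hence, over $\bar K$, the form $\omega$ is proportional either to a closed form or to
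$$dy-(ay+b)\,dx, \tag{1.1}$$
with $x,y$ algebraically independent and $a,b$ algebraic over $\mathbb C(x)$.

**(C)** A $G$-function is a power series over $\bar{\mathbb Q}$ that satisfies a linear differential equation over $\bar{\mathbb Q}(u)$, and for which the conjugates and the common denominators of the coefficients grow at most geometrically. The minimal operator of a nonzero $G$-function is Fuchsian with rational exponents. At an ordinary algebraic point, all its solutions with algebraic coefficients are $G$-functions (Chudnovsky, André, Katz; see [An00, §3]). A $G$-function whose reciprocal is a $G$-function is algebraic [An89, p. 123].

**(D)** [Ka72, §7]. On a smooth variety over a finite field, the Cartier operator $\mathcal C$ on closed 1-forms satisfies
$$\big((\mathcal C\alpha)(v)\big)^p=\alpha(v^p)-v^{p-1}(\alpha(v)). \tag{1.2}$$
It commutes with pullback, including pullback to a field of Laurent series, where
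$$\mathcal C\Big(\sum c_jt^j\,\frac{dt}t\Big)=\sum c_{pj}^{1/p}\,t^j\,\frac{dt}t. \tag{1.3}$$

## 2. Twisted closed forms and integrability by quadratures

### 2.1 General concepts

**Definition 2.1.** *a) An algebraic 1-form $\omega$ is twisted closed if $d\omega=\eta\wedge\omega$ for some closed algebraic 1-form $\eta$.*

*b) A foliation $\mathcal F$ of corank $q$ is integrable by quadratures if the algebraic 1-forms vanishing on $\mathcal F$ have a basis $\omega_1,\dots,\omega_q$ such that*
$$d\omega_i\equiv\eta_i\wedge\omega_i,\qquad d\eta_i\equiv0\pmod{\omega_1,\dots,\omega_{i-1}} \tag{2.1}$$
*for some algebraic 1-forms $\eta_i$.*

The relations (2.1) are preserved by the *triangular changes*
$$\omega_i'\equiv f_i\,\omega_i,\qquad \eta_i'\equiv\eta_i+df_i/f_i\pmod{\omega_1,\dots,\omega_{i-1}}. \tag{2.2}$$
They are also preserved if we restrict the forms to the general fiber of a map and discard each $\omega_i$ that becomes dependent on its predecessors.

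*Example (Hamiltonian systems):* Let $H_1,\dots,H_n$ be independent rational functions in involution on an algebraic symplectic variety of dimension $2n$. Their Hamiltonian fields commute, so the dual forms $\theta_1,\dots,\theta_n$ on the level sets are closed modulo the $dH_j$. The sequence $dH_1,\dots,dH_n,\theta_2,\dots,\theta_n$ satisfies (2.1) with all $\eta_i=0$, and it defines the flow of $H_1$.

*Example (Liouvillian first integrals):* Consider a tower $\bar K=L_0\subset\dots\subset L_m$ of partial differential fields. Assume that $L_{j+1}$ is the algebraic closure of $L_j(\theta)$, where $d\theta$ or $d\theta/\theta$ is a closed form with coefficients in $L_j$. A *Liouvillian first integral* is an $I\in L_m$ such that $dI$ vanishes on $\mathcal F$.

The next lemma relates the second example to definition 2.1. The argument goes back to Singer [Si92]; see [Ca11] and [ACPW25] for higher dimensions.

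**Lemma 2.2.** *Let $V$ be a space of algebraic 1-forms that vanish on $\mathcal F$ and generate a differential ideal. Let $I$ be a Liouvillian first integral with $dI\not\equiv0$ modulo $V$. Then there are algebraic forms $\omega,\eta$ such that $\omega$ vanishes on $\mathcal F$ and, modulo $V$,*
$$\omega\not\equiv0,\qquad d\omega\equiv\eta\wedge\omega,\qquad d\eta\equiv0.$$
*In particular, a foliation of corank $q$ with $q$ functionally independent Liouvillian first integrals is integrable by quadratures.*

*Proof.* We work modulo $V$. The pair $(dI,0)$ has the required properties over $L_m$, so it is enough to descend a pair $(\omega,\eta)$ from $L_{j+1}$ to $L_j$. We may assume that $\theta$ is transcendental over $L_j$, with $d\theta=\theta^\epsilon\alpha$ and $\epsilon\in\{0,1\}$. Expand in Puiseux series in $\theta^{-1}$, on which $d$ acts termwise. Let $\theta^a\omega_0$ and $\theta^b\eta_0$ be the leading terms of $\omega$ and $\eta$. The form $\omega_0$ vanishes on $\mathcal F$.

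If $b\le0$ or $\eta=0$, the coefficient $\eta_*$ of $\theta^0$ in $\eta$ is closed, and $d\omega_0=(\eta_*-\epsilon a\alpha)\wedge\omega_0$.

If $b>0$, then $\eta_0\wedge\omega_0=0$, so $\eta_0$ vanishes on $\mathcal F$. Moreover $d\eta=0$ gives $d\eta_0=-\epsilon b\,\alpha\wedge\eta_0$.

In both cases we have a pair over $L_j$. The last assertion follows by induction, starting from $V=0$. ∎

### 2.2 Restriction to the closure of a leaf

Definition 2.1 only concerns the generic point of $X$. In this section we show that it also governs the special leaves. The result is in the spirit of the Morales–Ramis theorem, and of Casale's theorem [Ca09] that integrability by quadratures forces the variational equations to be solvable. We begin with divisors.

**Lemma 2.3.** *Let $\mathcal F$ be integrable by quadratures and tangent to a prime divisor $D$ whose general point is regular. Then $\mathcal F|_D$ is integrable by quadratures.*

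*Proof.* Take a normal finite cover on which the forms in (2.1) are rational. Choose a prime divisor over $D$, with function field $\kappa$ and local equation $s$. Let $\Lambda$ be the module of logarithmic 1-forms at its generic point. Then
$$\Lambda/s\Lambda=\Omega^1_{\kappa}\oplus\kappa\,\tau,\qquad\tau=ds/s.$$
The operator $d$ preserves $\bigwedge^\bullet\Lambda$ and $s\bigwedge^\bullet\Lambda$. The induced operator is the usual one on $\Omega^\bullet_\kappa$, and it kills $\tau$. We denote reduction modulo $s$ by a bar. After a triangular change, $\omega_1,\dots,\omega_q$ are part of a basis of $\Lambda$.

*Claim:* the $\bar\omega_i$ satisfy relations of the form (2.1).

Work modulo $\omega_1,\dots,\omega_{i-1}$. If $\eta_i$ has a representative in $\Lambda$, we simply reduce (2.1). Otherwise $\eta_i\equiv s^b\eta'$ with $b<0$, $\eta'\in\Lambda$ and $\bar\eta'\not\equiv0$. The leading terms of (2.1) give
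$$\bar\eta'\wedge\bar\omega_i\equiv0,\qquad d\bar\eta'\equiv-b\,\tau\wedge\bar\eta'.$$
Thus $\bar\eta'\equiv f\bar\omega_i$ with $f\in\kappa^*$, and $d\bar\omega_i\equiv(-b\tau-df/f)\wedge\bar\omega_i$. This proves the claim. Call the resulting twists $\xi_i$.

It remains to remove $\tau$. The combinations of the $\bar\omega_i$ that lie in $\Omega^1_\kappa$ vanish on $\mathcal F|_D$, which has corank $q-1$. So there is a first index $j$ with $\bar\omega_j\notin\Omega^1_\kappa$. Subtracting multiples of $\bar\omega_j$, we arrange that $\bar\omega_i,\xi_i\in\Omega^1_\kappa$ for $i>j$. For $i<j$, comparing the terms containing $\tau$ in (2.1) shows that $\xi_i\in\Omega^1_\kappa$ already.

Now apply to the relations with $i\neq j$ the algebra retraction onto $\Omega^\bullet_\kappa$ that kills $\bar\omega_j$. We find that the $q-1$ forms $\bar\omega_i$, $i\ne j$, satisfy (2.1) in $\Omega_\kappa^\bullet$. They define $\mathcal F|_D$. ∎

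**Theorem 2.4.** *Let $\mathcal F$ be integrable by quadratures. Let $\mathcal L$ be a germ of leaf at a regular point and $Z$ its Zariski closure. Then $\mathcal F|_Z$ is integrable by quadratures.*

*Proof.* The ideal of functions vanishing on $\mathcal L$ is stable under $\mathcal F$, so $\mathcal F$ is tangent to $Z$. Every open piece of $\mathcal L$ is Zariski dense in $Z$. We may therefore move the base point $z_0$ along $\mathcal L$ into any dense open subset of $Z$. In particular, we may assume that $X$ and $Z$ are smooth and that $\mathcal F$ is regular.

We argue by induction on $\dim X$. By lemma 2.3 we may assume that $Z$ has codimension $m+1\ge2$. Blow up $Z$ and let $E\to Z$ be the exceptional $\mathbb P^m$-bundle. Vector fields tangent to $Z$ lift to the blow-up, so the lifted foliation is regular along $E$ and tangent to $E$. Its restriction $\mathcal F_E$ projects isomorphically onto $\mathcal F|_Z$, and its leaves define a parallel transport between the fibers $E_z$ by projective isomorphisms. By lemma 2.3, $\mathcal F_E$ is integrable by quadratures.

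*Claim:* some leaf of $\mathcal F_E$ over $\mathcal L$ has a Zariski closure $Z_1$ that is generically finite over $Z$.

The claim implies the theorem. Indeed, $\mathcal F_E|_{Z_1}$ is integrable by quadratures by the induction hypothesis, and definition 2.1 does not change under generically finite covers.

To prove the claim, restrict a sequence (2.1) for $\mathcal F_E$ to the fibers of $E\to Z$ and discard the dependent forms. Since $\mathcal F_E$ contains no nonzero vertical vector, we are left with a relative coframe $\omega_1,\dots,\omega_m$ and twists $\eta_i$ satisfying (2.1). Over a dense open set $E^\circ\subset E$ these data have finitely many regular branches.

Call a 1-jet of fiberwise coframe at $e\in E^\circ$ *adapted* to a branch if it is the jet of a triangular change (2.2) of that branch with
$$\eta_i'(e)\in\langle\omega_1(e),\dots,\omega_{i-1}(e)\rangle\quad\text{for all }i.$$
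The set of adapted jets is unchanged by triangular changes of the branch. Conversely, it determines the branch up to such changes, because it determines the flag spanned by the $\omega_i$ and each $\eta_i$ modulo $\omega_1,\dots,\omega_{i-1}$. Let $\Sigma$ be the Zariski closure of the adapted jets of all branches, taken in the bundle of 1-jets of fiberwise coframes of $E$.

Let $v$ be a section of $\mathcal F_E$ lifted from $Z$. Contracting the relations (2.1) on $E$ with $v$ gives
$$L_v\omega_i\equiv\eta_i(v)\,\omega_i,\qquad L_v\eta_i\equiv d(\eta_i(v))\pmod{\omega_1,\dots,\omega_{i-1}}.$$
So the flow of $v$ acts on each branch by triangular changes, and its prolongation preserves $\Sigma$. Hence parallel transport along $\mathcal L$ carries $\Sigma_{z_0}$ onto $\Sigma_z$.

Take $z_0$ general and let $H\subset\operatorname{Aut}(E_{z_0})$ be the stabilizer of $\Sigma_{z_0}$. It is a linear algebraic group. We show that $\mathfrak g=\operatorname{Lie}H$ is solvable. On a small open subset of $E_{z_0}\cap E^\circ$ the flows of $\mathfrak g$ preserve each of the finitely many branches up to triangular changes. Fix one branch, and let $\mathfrak g_i\subset\mathfrak g$ be the subalgebra annihilated by $\omega_1,\dots,\omega_i$.

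On a local leaf of $\omega_1=\dots=\omega_{i-1}=0$ consider the function
$$x_i=\int e^{-\int\eta_i}\,\omega_i.$$
It is defined up to affine transformations, also when we allow triangular changes. The algebra $\mathfrak g_{i-1}$ is tangent to this leaf and acts on $x_i$ by affine vector fields. Its second derived algebra therefore lies in $\mathfrak g_i$. Since $\mathfrak g_m=0$, the algebra $\mathfrak g$ is solvable.

By Borel's fixed point theorem $H$ has a finite orbit $He\subset E_{z_0}$. Consider the set of points $g(e)$, where $z\in Z$ and $g:E_{z_0}\to E_z$ is a projective isomorphism carrying $\Sigma_{z_0}$ onto $\Sigma_z$. This set is constructible. It has finite fibers over $Z$, since for fixed $z$ two such $g$ differ by an element of $H$. Finally, it contains the leaf of $\mathcal F_E$ through $e$. This proves the claim. ∎

### 2.3 Closed forms and commutative groups

In this section we place a closed form in a finite dimensional space on which the Cartier operator acts. We also extend (A) from number fields to arbitrary $k$. All groups are connected, commutative and algebraic. The first lemma is classical.

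**Lemma 2.5.** *Let $\eta$ be a closed rational 1-form on $X$.*

*i) There are a group $G$, an invariant form $\beta$ and a rational map $\varphi:X\dashrightarrow G$ with $\eta=\varphi^*\beta$, such that the image of $\varphi$ contains $0$ and generates $G$. The map $\varphi^*$ is then injective on invariant forms.*

*ii) With these data, $\eta=dh/h$ for some $h\in\bar K^*$ if and only if the hyperplane*
$$\mathfrak h_\eta=\ker(\beta-dz/z)\subset\operatorname{Lie}(G\times\mathbb G_m)$$
*is algebraic.*

*Proof.* Let $U\subset X$ be a smooth affine open set on which $\eta$ is regular. The map from $U$ to its semi-abelian Albanese variety $J$ is an isomorphism on $H^1_{dR}$. Since $U$ is affine, it lifts to the universal vector extension $J^\natural$, whose invariant forms represent all of $H^1_{dR}(J)$. So $\eta$ is the pullback of an invariant form plus an exact form, i.e. the pullback of an invariant form on $J^\natural\times\mathbb G_a$. Now translate and pass to the subgroup generated by the image.

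The subgroup generated by an irreducible subvariety $Y\ni0$ is the image of a power of $Y$ under sums and differences. Hence an invariant form that vanishes on $Y$ vanishes on this subgroup. This gives the injectivity in i).

If $\eta=dh/h$, the same remark shows that a translate of the image of $(\varphi,h)$ generates a subgroup tangent to $\mathfrak h_\eta$. This subgroup surjects onto $G$, so its Lie algebra is $\mathfrak h_\eta$. Conversely, if $\mathfrak h_\eta=\operatorname{Lie}H$, then $H\to G$ is an isogeny. Thus $\varphi$ lifts to $H$ over $\bar K$, and we take for $h$ the $z$-coordinate of the lift. ∎

Call a subspace $\mathfrak h\subset\operatorname{Lie}G$ *dense* if it is not contained in the Lie algebra of a proper algebraic subgroup. The next lemma uses Serre's $\ell$-adic specialization argument [Se89, §10.6], which Noot [No95] applied to endomorphism rings.

**Lemma 2.6.** *Let $G$ and a dense subspace $\mathfrak h$ be defined over $R$. Then $\mathfrak h_s$ is dense in $\operatorname{Lie}G_s$ for a Zariski dense set of specializations $s:R\to\bar{\mathbb Q}$.*

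*Proof.* As $R$ can be localized, it is enough to find one $s$. By induction it is enough to lower the transcendence degree by one. So let the data be defined over $k_0(S)$, where $S$ is a smooth curve over a finitely generated field $k_0$. We look for a closed point $s$ in a given open subset of $S$.

After a finite extension, $G$ is an extension of an abelian variety $A$ by the product of a split torus $T$ and a vector group $V$. We may also assume that all elements of the finitely generated group
$$M=\operatorname{Hom}(G,\mathbb G_m)\oplus\operatorname{Hom}(G,A)$$
of geometric homomorphisms are defined over $S$. Let $M_s$ be the corresponding group for $G_s$.

A nonzero quotient of $G_s$ has a nonzero homomorphism to $\mathbb G_a$, to $\mathbb G_m$ or, by Poincaré reducibility, to $A_s$. So we must choose $s$ such that no nonzero homomorphism from $G_s$ to one of these three groups kills $\mathfrak h_s$.

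*Case: $\mathbb G_a$.* The space $\operatorname{Hom}(G_s,\mathbb G_a)$ is the kernel of the classifying map $V_s^*\to H^1(A_s,\mathcal O)$. After shrinking $S$ these spaces form a vector bundle. Its map to $\mathfrak h^*$ is generically injective, hence injective everywhere after shrinking $S$ again.

*Case: $\mathbb G_m$ and $A_s$.* For $f\in M$, the matrix entries of $df|_{\mathfrak h}$ lie in a fixed finitely generated additive group of rational functions on $S$. Their degrees are therefore bounded by some $\delta$. If $f\ne0$, one entry is nonzero, and it cannot vanish at a closed point of degree $>\delta$. So it suffices to find $s$ of degree $>\delta$ such that $M\otimes\mathbb Q\to M_s\otimes\mathbb Q$ is onto.

Let $\Gamma$ be the image of $\pi_1(S)$ in the automorphism group of the rational Tate module $V_\ell G$. It is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Let $S'\to S$ be the corresponding finite cover, and choose a map $S\to\mathbb P^1$ of degree $>\delta$. By Hilbert irreducibility, infinitely many $k_0$-points of $\mathbb P^1$ have an irreducible fiber in $S'$. They give points $s\in S$ of degree $>\delta$ whose Galois group also has image $\Gamma$.

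For such an $s$, Faltings' theorem [FaWü84, VI] identifies the geometric endomorphisms of both $A$ and $A_s$, tensored with $\mathbb Q_\ell$, with the commutant of $\operatorname{Lie}\Gamma$ on $V_\ell A$. This settles $\operatorname{Hom}(G,A)=\operatorname{End}A$.

A character of $G$ is determined by its restriction to $T$. A character $\chi$ of $T$ has a nonzero multiple extending to $G$ if and only if the point of $A^\vee$ classifying the pushout of $G/V$ by $\chi$ is torsion. By Kummer theory and the Mordell–Weil–Néron theorem, this holds if and only if the associated extension of $\Gamma$-modules
$$0\to\mathbb Q_\ell(1)\to\chi_*V_\ell G\to V_\ell A\to0$$
splits. This condition is the same at $s$ as at the generic point. ∎

**Corollary 2.7.** *Let $W$ be a space of invariant 1-forms on $G$, defined over $R$, whose reduction modulo every maximal ideal is stable under $\mathcal C$. Then $W^\perp\subset\operatorname{Lie}G$ is algebraic. In other words, $W$ is the space of invariant forms of a quotient of $G$.*

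*Proof.* For invariant $\alpha$ and $v$ the last term of (1.2) vanishes. So the reductions of $\mathfrak h=W^\perp$ are stable under $p$-th powers. Replace $G$ by the smallest subgroup whose Lie algebra contains $\mathfrak h$. By lemma 2.6 some specialization $\mathfrak h_s$ over a number field is dense, and by (A) it is algebraic. Hence $\dim\mathfrak h=\dim G$. ∎

## 3. Arithmetic properties

We now prove the two main theorems. In both proofs we consider the space of all invariant forms that vanish on a given object, first a foliation and then an arc, and show that its reductions are stable under $\mathcal C$. For a foliation of corank 1 defined by a closed form, the Cartier operator is used in a similar way in [Li26].

### 3.1 $p$-closed foliations

**Theorem 3.1.** *Let $\mathcal F$ be a foliation on a complex variety, $p$-closed for almost all $p$.*

*i) If $\mathcal F$ is integrable by quadratures, then it is algebraically integrable.*

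*ii) In general, every Liouvillian first integral of $\mathcal F$ is functionally dependent on the rational first integrals.*

*Proof.* Let $k\subset\bar K$ be the field of elements killed by $\mathcal F$. It is the algebraic closure of the field of rational first integrals. We view $\mathcal F$ as a foliation on a variety over $k$, namely a component of the geometric generic fiber of a map $X\dashrightarrow S$ given by a maximal independent set of rational first integrals.

This foliation is still $p$-closed for almost all $p$. Indeed, on models over $R$ the fiber over a closed point of $S$ is a subvariety of a reduction of $X$. The foliation is tangent to it, and restriction of tangent vector fields commutes with $p$-th powers.

*Claim:* no nonzero twisted closed form in $\Omega^1_{\bar K/k}$ vanishes on $\mathcal F$.

The claim implies i). If some $\omega_i$ in (2.1) had nonzero image in $\Omega^1_{\bar K/k}$, the first such image would be twisted closed. So all the images vanish, and $\mathcal F$ is the relative tangent space of $X\dashrightarrow S$. The claim also implies ii), by lemma 2.2 with $V$ spanned by the differentials of the elements of $k$.

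To prove the claim, suppose that $\omega\ne0$ vanishes on $\mathcal F$, with $d\omega=\eta\wedge\omega$ and $d\eta=0$. We pass to a cover on which these forms are rational.

For a rational map $\varphi$ to a group $G$ over $k$, let $W_\varphi$ be the space of invariant forms whose pullback vanishes on $\mathcal F$. It is the kernel of evaluation on finitely many tangent vectors to $\mathcal F$. Enlarge $R\subset k$ so that this evaluation matrix has constant rank. Then, for every maximal ideal $\mathfrak m$, the reduction of $W_\varphi$ is the space of all invariant forms modulo $\mathfrak m$ whose pullback vanishes on the reduction of $\mathcal F$.

*Case: $\omega$ is closed.* Write $\omega=\varphi^*\beta$ as in lemma 2.5. Since $\mathcal F$ is $p$-closed, (1.2) shows that the reductions of $W_\varphi$ are stable under $\mathcal C$. By corollary 2.7, $W_\varphi$ is the space of invariant forms of a quotient $\pi:G\to G'$. The map $\pi\circ\varphi$ is constant along $\mathcal F$. It is not constant, because $\beta\in W_\varphi$ and $\omega\neq0$. This contradicts the definition of $k$.

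*Case: $\omega$ is arbitrary.* Now write $\eta=\varphi^*\beta$ as in lemma 2.5. By the previous case and the injectivity of $\varphi^*$, we have $W_\varphi=0$. Reduce modulo $\mathfrak m$ and let $v$ be a section of $\mathcal F$. Then $L_v\omega=\eta(v)\omega$, and likewise $L_{v^p}\omega=\eta(v^p)\omega$. Since $L_{v^p}=(L_v)^p$, Jacobson's formula gives
$$\eta(v^p)=\eta(v)^p+v^{p-1}(\eta(v)).$$
By (1.2) the form $\eta-\mathcal C\eta$ vanishes on $\mathcal F$. As $W_\varphi=0$, we get $\mathcal C\beta=\beta$ modulo every $\mathfrak m$.

So $\beta-dz/z$ is fixed by $\mathcal C$, and $\mathfrak h_\eta$ is algebraic by corollary 2.7. By lemma 2.5, $\eta=dh/h$ with $h\in\bar K^*$. Then $\omega/h$ is closed, which contradicts the previous case. ∎

### 3.2 Integral arcs

The integrality of one leaf gives no direct control of the $p$-th powers of $\mathcal F$ away from that leaf, so the twist needs a different treatment. We work with two sets of complex Puiseux series.

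- $\mathfrak W$ is the set of $f\in(R\otimes\mathbb Q)((t^{1/e}))$, for some $R$ and $e$, whose coefficients of order $\le n(p)$ lie in $R_{(p)}$, for some function with $n(p)/p\to\infty$.
- $\mathfrak B\subset\mathfrak W$ is the set of $f\in R((t^{1/e}))$, for some $R$ and $e$, such that for every $s:R\to\bar{\mathbb Q}$ the specialized series $f_s$ has positive radius of convergence at every place, finite or infinite.

**Lemma 3.2.** *$\mathfrak B$ and $\mathfrak W$ are algebraically closed fields.*

*Proof.* Both are rings. They are fields because we may adjoin to $R$ the inverse of a leading coefficient. Let $y$ be a Puiseux series that is a simple root of a polynomial $P$ over one of them. After rescaling and replacing $t$ by a root, $y$ and the coefficients of $P$ are power series.

Let $r$ be the order of $P'(y)$, and write $y=y_0+t^{r+1}z$ with $y_0$ a polynomial and $z(0)=0$. Dividing the Taylor expansion of $P(y)=0$ by $t^{r+1}P'(y_0)$ gives
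$$z=t\,Q(t,z),$$
where $Q$ is a polynomial in $z$ whose coefficients are power series in the same field. The coefficient of $t^j$ in $z$ is an integer polynomial in the coefficients of $Q$ of order $<j$. This gives both integrality conditions. After a specialization, convergence at each place follows from the implicit function theorem. ∎

A Zariski dense arc on a variety $Z$ is a $\mathbb C$-embedding $\gamma$ of $\mathbb C(Z)$ into the Puiseux series. If it takes values in $\mathfrak W$ or $\mathfrak B$, so does any extension to the algebraic closure, by lemma 3.2. We fix such an extension and put $\gamma^*(f\,dg)=\gamma(f)\,\gamma(g)'\,dt$.

**Theorem 3.3.** *Let $\gamma$ be a Zariski dense arc on $Z$ and $\omega\ne0$ an algebraic 1-form on $Z$. Then $\gamma^*\omega\neq0$ in each of the following cases:*

*i) $\gamma$ takes values in $\mathfrak W$ and $\omega$ is closed;*

*ii) $\gamma$ takes values in $\mathfrak B$ and $\omega$ is twisted closed.*

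*Proof of i).* Replacing $Z$ by a cover and $t$ by a root, we may assume that $\omega=\varphi^*\beta_0$ is as in lemma 2.5 and that $\gamma$ is given by Laurent series. For an invariant form $\beta$ write
$$\gamma^*\varphi^*\beta=\sum_j c_j(\beta)\,t^j\,\frac{dt}{t},$$
and let $W$ be the common kernel of the $c_j$. There is an $N\ge1$ such that $W$ is already the common kernel of the finitely many nonzero $c_j$ with $j\le N$. Enlarge $R$ so that this finite matrix has entries in $R$ and constant rank.

Next we approximate $\gamma$ by $p$-integral points. Shrink $Z$ so that $\varphi$ is regular and
$$Z=\{(x_1,\dots,x_d,w):P(x,w)=0,\ \Delta(x,w)\ne0\},$$
where $\partial P/\partial w$ divides $\Delta$. Invert in $R$ the leading coefficients of $\gamma(\Delta)$ and $\gamma(\partial P/\partial w)$.

For large $p$, truncate the series $\gamma(x_i)$ and $\gamma(w)$ at order $n(p)$, and then correct $w$ by Newton's method in the $t$-adic topology. This gives a point $\gamma_p$ of $Z$ with values in $R_{(p)}((t))$ that agrees with $\gamma$ to order $n(p)-O(1)$. So the expansions of $\gamma_p^*\varphi^*\beta$ and $\gamma^*\varphi^*\beta$ agree to order $n(p)-c$, with $c$ independent of $p$ and $\beta$. After inverting finitely many primes we have $n(p)-c>pN$.

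Let $\mathfrak m$ be a maximal ideal of residue characteristic $p$, and reduce $\gamma_p$ to a point with values in $(R/\mathfrak m)((t))$. If $\beta$ lies in the reduction of $W$, its pullback has no terms with $j\le pN$. By (1.3) the pullback of $\mathcal C\beta$ has no terms with $j\le N$. These terms are computed by the reductions of the $c_j$, so $\mathcal C\beta$ lies in the reduction of $W$.

By corollary 2.7, $W$ is the space of invariant forms of a quotient $\pi:G\to G'$. The arc $\pi\circ\varphi\circ\gamma$ has zero derivative, so it is constant. Since $\gamma$ is Zariski dense, $\pi\circ\varphi$ is constant. Hence $\varphi^*W=0$, and $\beta_0\notin W$.

*Proof of ii).* Suppose that $\gamma^*\omega=0$. By (B) and i) we may assume that $\omega$ is the form (1.1). We identify functions with their images in $\mathfrak B$.

After replacing $t$ by a root, $x,y,a,b$ are Laurent series. A suitable root $u$ of $x-x(0)$ or of $1/x$ has order 1 in $t$. Reversion and composition of series preserve the conditions defining $\mathfrak B$, so we can take $u$ as the variable. Changing notation, we obtain a series $y(u)\in\mathfrak B$, transcendental over $\mathbb C(u)$, with
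$$y'=ay+b. \tag{3.1}$$
Here $a,b$ lie in a finite extension $F\subset\mathbb C((u))$ of $\mathbb C(u)$.

*Claim:* the equation $h'=ah$ has a nonzero algebraic solution.

Given the claim, $\omega$ is proportional to the closed algebraic form $d(y/h)-(b/h)\,du$, which contradicts i).

*Case: $y,a,b$ have coefficients in $\bar{\mathbb Q}$.* By (3.1), $y$ satisfies a linear differential equation over $\bar{\mathbb Q}(u)$. Its coefficients are integral outside finitely many places, and it converges at all places. So $y$ is a $G$-function up to a power of $u$. Let $L$ be its minimal operator.

Differentiating (3.1) gives $Ly=Ay+B$ with $A,B$ algebraic. Here $A$ is the differential polynomial in $a$ such that $Lh=Ah$ whenever $h'=ah$. Since $y$ is transcendental, $A=0$. The same identity then holds for all conjugates $a=a_1,\dots,a_r$ over $\bar{\mathbb Q}(u)$.

Take an algebraic point $u_0$ that is ordinary for $L$ and at which the $a_j$ are holomorphic. Put $h_j=\exp\int_{u_0}^u a_j$. The $h_j$ are solutions of $L$, so they are $G$-functions by (C). Their product is a $G$-function with rational logarithmic derivative. Its minimal operator has order 1 and is Fuchsian with rational exponents, so the product is algebraic. Therefore
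$$1/h_1=h_2\cdots h_r\,(h_1\cdots h_r)^{-1}$$
is a $G$-function, and $h_1$ is algebraic by (C).

*Case: arbitrary coefficients.* Suppose that the claim fails. Apply lemma 2.5 to the form $\eta=a\,du$ on the smooth projective curve with function field $F$. The hyperplane $\mathfrak h_\eta$ is not algebraic, so it is dense. For each residue $\rho\notin\mathbb Q$ of $\eta$, the line of slope $\rho$ in $\operatorname{Lie}\mathbb G_m^2$ is also dense.

Spread out all the data over $R$, so that the specialized curves are irreducible and still generate $G_s$. Apply lemma 2.6 to the product of the dense subspaces above, and then lemma 2.5 ii) to the specializations. We get a Zariski dense set of $s:R\to\bar{\mathbb Q}$ such that:

1) the equation $h'=a_sh$ has no nonzero algebraic solution;

2) every residue of $\eta$ that is not in $\mathbb Q$ stays outside $\mathbb Q$.

By 1) and the previous case, $y_s$ is algebraic. By 1) again, it is the only algebraic solution of the specialized equation (3.1). So it is a rational function on the specialized curve.

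The poles of $y_s$ lie among those of $a_s\,du$ and $b_s\,du$. Suppose that $y_s$ has a pole whose order $m$ is at least the pole order of $b_s\,du$ at that point. Then the identity
$$\frac{dy_s}{y_s}=a_s\,du+\frac{b_s\,du}{y_s}$$
shows that $-m$ is a residue of $a_s\,du$. By 2), $m$ is bounded independently of $s$. So the degree of $y_s$ is bounded independently of $s$.

It follows that there is an $N'$ such that the series $u^iy_s^j$, $0\le i,j\le N'$, are linearly dependent for all these $s$. Linear dependence is expressed by the vanishing of minors, which are elements of $R$. By Zariski density the $u^iy^j$ are linearly dependent. This contradicts the transcendence of $y$. ∎

**Remarks:** 1) Convergence cannot be dropped in ii). Euler's series $\sum n!\,t^n$ is transcendental and satisfies $t^2y'+(t-1)y+1=0$.

2) Part ii) does not extend to all Riccati equations. The logarithmic derivative of $\sum\binom{2n}{n}^2t^n$ is a convergent transcendental series with integer coefficients, and it satisfies one. In both examples $t=0$ is a singular point of the equation, so they do not contradict the conjecture of Lam and Litt.

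### 3.3 Integral leaves

**Theorem 3.4.** *Let $\mathcal F$ be a foliation on a complex variety $X$, integrable by quadratures.*

*i) Every integral leaf through a regular point of $\mathcal F$ is algebraic.*

*ii) If the $\eta_i$ can be taken to be zero, there is a proper closed subset $D\subset X$ such that every weakly integral leaf not contained in $D$ is algebraic. In corank 1 one can take $D=\emptyset$.*

*Proof.* Let $\mathcal L$ be the leaf, with coordinates $u_1,\dots,u_r$ as in definition 1.2, and let $Z$ be its Zariski closure. Suppose that $\dim Z>r$.

*Claim:* there is a Zariski dense arc $\gamma$ on $Z$ contained in $\mathcal L$. It takes values in $\mathfrak W$ if $\mathcal L$ is weakly integral, and in $\mathfrak B$ if $\mathcal L$ is integral.

We substitute $u_j=f_j(t)$, where the $f_j\in t\mathbb Z[[t]]$ have coefficients 0 and 1. The tuples $f=(f_1,\dots,f_r)$ form a Cantor set.

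For a nonzero $g\in\mathbb C[[u]]$, the condition $g(f)=0$ defines a closed subset of this Cantor set. It has empty interior. Otherwise $g$ would vanish on a product of $r$ infinite subsets of $t\mathbb C[[t]]$. This is impossible by induction on $r$, because by Weierstrass preparation a nonzero power series in one variable over $\mathbb C[[t]]$ has finitely many zeros in $t\mathbb C[[t]]$.

The formal leaf and $Z$ are defined over a countable algebraically closed field $k_0$. By Baire's theorem there is an $f$ such that no nonzero function on $Z$, defined over $k_0$ and regular at the base point, vanishes on the resulting arc. Since $k_0((t))$ and $\mathbb C$ are linearly disjoint over $k_0$, the arc is Zariski dense over $\mathbb C$.

The substitution preserves both integrality conditions. In the integral case, enlarge $R$ so that the base point is a regular point of a model of $\mathcal F$, with local coordinates $(u,y)$ and with $du$ a coframe of $\mathcal F$ at that point. Every specialization of $y(u)$ is then a leaf through a regular point. So it converges at every place, by Cauchy's theorem and its $p$-adic analogue. The $f_j$ also converge at every place. This proves the claim.

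i) By theorem 2.4, $\mathcal F|_Z$ is integrable by quadratures, and it has positive corank. The first form of a sequence (2.1) for it is a nonzero twisted closed form on $Z$ vanishing on $\mathcal F|_Z$. It therefore vanishes on $\gamma$, which contradicts theorem 3.3 ii).

ii) Choose $D$ so that the $\omega_i$ are regular and pointwise independent on a finite étale cover of $X\setminus D$. If $Z\not\subset D$, restrict them to a component of the preimage of $Z$. They do not all restrict to zero, since $\dim Z>r$. The first nonzero restriction is closed and vanishes on $\gamma$, which contradicts theorem 3.3 i). In corank 1 a non-algebraic leaf has $Z=X$, so no exception is needed. ∎

We end with first order equations. An irreducible polynomial $P(z,y,w)$ involving $w$ defines the equation $P(z,f,f')=0$. Its first integrals are those of the foliation $dy-w\,dz=0$ on the surface $P=0$. In the next statement the initial condition may be singular.

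**Corollary 3.5.** *Let $f$ be a power series with $P(z,f,f')=0$. Then $f$ is algebraic in each of the following cases:*

*i) the equation has a nonconstant Liouvillian first integral, and $f\in\mathbb Z[[z]]$ has positive radius of convergence;*

*ii) the foliation is defined by a closed algebraic form, and $f\in\mathfrak W$.*

*Proof.* If $f$ is transcendental, then $(z,f,f')$ is a Zariski dense arc on the surface $P=0$, and $dy-w\,dz$ vanishes on it. In case i) this arc takes values in $\mathfrak B$, and the form is twisted closed by lemma 2.2. Both cases contradict theorem 3.3. ∎

The hypothesis on the foliation in ii) holds for all autonomous equations $P(f,f')=0$. By [PrSi83] it also holds for all rational equations $f'=g(z,f)$ with an elementary first integral. For these equations we therefore obtain the conjecture of Lam and Litt in its strongest form.
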